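\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\BS}{BS_{\mathbb R^2_+}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Measure vorticity and the no-slip condition]{The Navier-Stokes equations in planar domains with a measure as initial vorticity: existence and uniqueness without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
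We prove that the Navier-Stokes equations in the half-plane, with the no-slip boundary condition, have a global solution for every finite measure as initial vorticity. This solution is unique among all solutions whose vorticity is bounded in $L^1$. Earlier theorems required either a small atomic part or a single point vortex, and in the second case uniqueness was known only near the Lamb-Oseen vortex. We deduce the result from a global well-posedness theorem in Kato's class which holds in every open subset of the plane. The proof combines a rescaling argument at each atom with an energy inequality of Nash type, and needs no description of the boundary layer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main results}

This paper concerns viscous planar flows that stick to a wall and whose initial vorticity is only a finite measure. Such data include point vortices, vortex sheets and their superpositions. With the viscosity normalized to one, the velocity $U$ and the pressure $p$ in an open set $\Omega\subset\R^2$ solve
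\begin{align}\label{NS}
\left\{
\begin{aligned}
\pa_tU-\Delta U+U\cdot\nabla U+\nabla p&=0,\qquad \dv U=0\quad\text{in }\Omega,\\
U|_{\pa\Omega}&=0,\qquad U|_{t=0}=U_0.
\end{aligned}
\right.
\end{align}
Inside $\Omega$, the vorticity $\omega=\curl U=\pa_1U_2-\pa_2U_1$ obeys
\begin{align}\label{vort}
\pa_t\omega+U\cdot\nabla\omega=\Delta\omega.
\end{align}

The model case is $\Omega=\R^2_+=\{x_2>0\}$. Let $\cM(\Omega)$ be the space of finite signed measures on $\Omega$. Put $K(x)=x^\perp/(2\pi|x|^2)$ and $y^*=(y_1,-y_2)$. The velocity generated by $\mu\in\cM(\R^2_+)$ is
\begin{align}\label{BS}
U_0(x)=\BS[\mu](x):=\int_{\R^2_+}\big(K(x-y)-K(x-y^*)\big)\,d\mu(y).
\end{align}
The kernel vanishes when $y_2=0$, so nothing would be gained by letting $\mu$ charge the boundary. The field $U_0$ slips along the wall with speed
\[
\gamma_\mu(x_1)=\frac1\pi\int_{\R^2_+}\frac{y_2}{(x_1-y_1)^2+y_2^2}\,d\mu(y).
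\]
The no-slip condition therefore creates a vortex sheet on the wall at once, and the initial condition takes the form
\begin{align}\label{limit}
\omega(t)\rightharpoonup\mu-\gamma_\mu\,\delta_{\pa\R^2_+}\quad\text{vaguely in }\cM(\overline{\R^2_+})\text{ as }t\to0^+.
\end{align}

In the whole plane the problem is settled. Solutions for arbitrary finite measures were constructed by Cottet \cite{Cottet} and by Giga, Miyakawa and Osada \cite{GMO}, and uniqueness was proved in \cite{GMO} when the atomic part is small. Gallay and Wayne \cite{GW} showed that the only solution with $L^1$-bounded vorticity issuing from $\alpha\delta_0$ is the Lamb-Oseen vortex $(\omega,U)=(\alpha G_t,\alpha\Theta)$, where
\[
G_t(x)=\frac1{4\pi t}e^{-|x|^2/4t},\qquad \Theta(t,x)=K(x)\big(1-e^{-|x|^2/4t}\big).
\]
Gallagher and Gallay \cite{GG} then proved uniqueness for every finite measure. For bounded domains with the boundary condition $\omega=0$, see Miyakawa and Yamada \cite{MY}.

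A no-slip wall produces vorticity, and the a priori $L^1$ bound behind these works is lost. In the half-plane, Abe \cite{Abe} obtained global well-posedness for measures whose atomic part is small. The first results for a large atom are due to Dalibard and Gallay \cite{DG} and, by a different method, to Wang, Yue and Zhang \cite{WYZ}.

\begin{theorem}[\cite{DG,WYZ}]\label{thm:known}
Let $\mu=\alpha\delta_{x_0}$ with $\alpha\in\R$ and $x_0\in\R^2_+$. Then \eqref{NS}, \eqref{BS} has a global solution with $(U,\omega)(t)\in L^{2,\infty}\times L^1$ which satisfies \eqref{limit}. It is unique among solutions that are close to the Lamb-Oseen vortex for small times.
\end{theorem}

In \cite{DG}, closeness means that $\omega$ is bounded in $L^1$ and that
\begin{align}\label{DGcond}
\sup_{0<t<T}t^\beta\|\omega(t)-\alpha G_t(\cdot-x_0)\|_{L^{4/3}}<\infty\quad\text{for some }\beta<1/4.
\end{align}
In \cite{WYZ}, closeness is measured in a weighted $H^1$ norm, and the solution must also be close to an initial layer corrector in an analytic norm near the wall. A construction for measures supported away from the wall is outlined in \cite[Remark 1.6]{WYZ}, and \cite{DG} notes that its proof adapts to finitely many Dirac masses. Three questions are left open in \cite[Remark 1.5 and Section 1.5]{DG}: whether all finite measures can be allowed, whether \eqref{DGcond} is needed for uniqueness, and whether other domains can be treated. We address all three.

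Let $S(t)$ be the Stokes semigroup and $\PP$ the Helmholtz projection. A \emph{mild solution} in $\R^2_+$ on $(0,T)$ is a field $U\in C((0,T);L^4_\sigma(\R^2_+))$ such that
\begin{align}\label{mild}
U(t)=S(t-s)U(s)-\int_s^tS(t-t')\PP\dv(U\otimes U)(t')\,dt',\qquad0<s<t<T.
\end{align}
This definition imposes nothing as $t\to0$. It covers the solutions of \cite{Abe} and of \cite[Definition 1.2]{DG}, whose integral equation for $\omega$ is the curl of \eqref{mild}.

\begin{theorem}\label{thm:half}
Let $\mu\in\cM(\R^2_+)$ be arbitrary.
\begin{enumerate}[label=(\arabic*)]
\item There is a mild solution on $(0,\infty)$ which satisfies \eqref{limit} and, for every $T<\infty$,
\begin{align}\label{bounds}
\sup_{0<t<T}\Big(\|U(t)\|_{L^{2,\infty}}+\|\omega(t)\|_{L^1}+t^{1/2}\|\omega(t)\|_{L^2}\Big)<\infty.
\end{align}
\item Any mild solution on an interval $(0,T)$ such that $\sup_{0<t<T}\|\omega(t)\|_{L^1}<\infty$, and such that $\omega(t)\to\mu$ as $t\to0$ in the sense of distributions in the open half-plane, coincides with this one.
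\end{enumerate}
\end{theorem}

Now let $\Omega\subset\R^2$ be any nonempty open set. Let $\cD$ be the space of smooth divergence-free fields with compact support in $\Omega$. Denote by $H$, $V$ and $\widehat V$ its closures for the norms $\|\phi\|_{L^2}$, $\|\phi\|_{H^1}$ and $\|\phi\|_{L^4}+\|\nabla\phi\|_{L^2}$. Their elements are extended by zero to $\R^2$. Fix a radial $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$, and set
\[
\rho(y)=\min\{1,\dist(y,\pa\Omega)\},\qquad\chi_y(x)=\chi\Big(\frac{x-y}{\rho(y)}\Big).
\]
We consider initial velocities of the form
\begin{align}\label{data}
U_0=\int_\Omega\chi_y\,K(\cdot-y)\,d\mu(y)+h+b,\qquad(\mu,h,b)\in\cM(\Omega)\times H\times\widehat V.
\end{align}
The first term is the singular part of the Biot-Savart law. The second is any field of finite energy. The third prescribes the behavior at infinity, and can be taken to be zero if $\Omega$ is bounded.

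We work in Kato's class \cite{Kato},
\[
X_T=\Big\{U\in C((0,T];L^4(\R^2)):\ \|U\|_{X_T}:=\sup_{0<t\le T}t^{1/4}\|U(t)\|_{L^4}<\infty\Big\}.
\]
A \emph{Kato solution} of \eqref{NS}, \eqref{data} on $(0,T]$ is a field $U\in X_T$ such that $U-b\in L^1(0,T;V)$ and
\begin{align}\label{weak}
\langle U(t),\phi\rangle+\int_0^t\langle\nabla U-U\otimes U,\nabla\phi\rangle\,ds=\langle U_0,\phi\rangle,\qquad\phi\in\cD,\quad0<t\le T.
\end{align}
The norm $\|U\|_{X_T}$ is only required to be finite.

\begin{theorem}\label{thm:general}
Let $\Omega\subset\R^2$ be a nonempty open set, let $U_0$ be given by \eqref{data}, and let $0<T<\infty$. Then \eqref{NS} has exactly one Kato solution on $(0,T]$. If $\sum_j\alpha_j\delta_{y_j}$ is the atomic part of $\mu$, then
\begin{align}\label{oseen}
\lim_{t\to0}t^{1/4}\Big\|U(t)-\sum_j\alpha_j\Theta(t,\cdot-y_j)\Big\|_{L^4}=0.
\end{align}
The map $(\mu,h,b)\mapsto U$ is locally Lipschitz from $\cM(\Omega)\times H\times\widehat V$ to $X_T$, where $\cM(\Omega)$ carries the total variation norm.
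\end{theorem}

\begin{remark}
In both theorems $\mu$ may have infinitely many atoms, of any signs and sizes. The atoms may accumulate at the boundary, and the diffuse part may reach it. Theorem \ref{thm:half} is the no-slip counterpart of the existence and uniqueness theorem of \cite{GG}. Its second part improves on Theorem \ref{thm:known} already for one point vortex.
\end{remark}

\begin{remark}
Suppose that $\Omega\ne\R^2$ is a simply connected domain, however rough, or a bounded $C^2$ domain. Then the Biot-Savart velocity of every $\mu\in\cM(\Omega)$ has the form \eqref{data}; see Lemma \ref{lem:BS}. In an exterior domain, the choice $b=\beta(1-\chi(\cdot/R))K$ with $R$ large allows any circulation $\beta$ at infinity.
\end{remark}

\begin{remark}
The $L^1$ bound on the vorticity is proved here only in the half-plane. Some of our constants come from compactness, so the method gives no information on the inviscid limit. The finer boundary layer estimates of \cite{WYZ} were designed for that problem, which is studied in \cite{WYZ2}.
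\end{remark}

\subsection{Main ideas}

Let $U^S$ be the Stokes flow with data $U_0$, and let $\overline U$ be the sum of Oseen vortices in \eqref{oseen}. The difference $w=U-U^S$ has finite energy. It can thus be estimated by the $L^2$ theory of the Stokes operator, which is available in every open set (see \cite{KO,Sohr}). It solves an equation of the form
\[
(I+L)w=\text{small terms}+\text{a quadratic term},
\]
where $L$ is the Duhamel operator linearized at $\overline U$. Two things have to be proved.

The first is that $I+L$ is invertible on $X_T$ for small $T$, although $L$ is not small. If this failed, rescaling around one of the atoms would give a nonzero solution, with zero initial data, of the equation linearized at an Oseen vortex. Each atom is an interior point, so the wall disappears in the limit. The whole-plane stability theory of \cite{GW,GG} then excludes such a solution.

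The second is that $w$ is small near $t=0$ for \emph{every} Kato solution. The same rescaling, with the uniqueness theorem of \cite{GW}, shows that $w$ is small in the vortex cores. The energy $E=\|w\|_{L^2}^2$ then satisfies an inequality of Nash type,
\[
tE'(t)\le-cE(t)^2+o(1).
\]
As $E$ is bounded, this forces $E(t)\to0$. This single estimate controls the boundary layer and the diffuse part of the vorticity.

For Theorem \ref{thm:half} we must also show that an $L^1$ bound on $\omega$ implies $U\in X_T$. An interior estimate for \eqref{vort} shows that the vorticity lying in the layer $\{x_2\le\sqrt t\}$ generates a velocity of bounded energy. The remaining vorticity generates a velocity of size $t^{-1/4}$ in $L^4$. An energy estimate on $[t,2t]$ then gives the bound.

Several tools are borrowed. Rescaling combined with a Liouville theorem was used by Gallay and \v Sver\'ak \cite{GS} to prove uniqueness of viscous vortex rings. Truncated Oseen vortices appear in the work of Gallay and Maekawa \cite{GM} on exterior flows. Energy estimates for a finite-energy part of an infinite-energy solution go back to Calder\'on \cite{Cal} and to Gallagher and Planchon \cite{GP}.

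\subsection{Notations}

\begin{enumerate}[label=(\arabic*)]
\item We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing and $\|\mu\|$ for the total variation. The space $L^p_\sigma$ is the closure of $\cD$ in $L^p$.
\item We set $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\pa_2,\pa_1)$, $(\nabla\phi)_{ik}=\pa_k\phi_i$, $(\dv F)_i=\sum_k\pa_kF_{ik}$ and $u\odot v=u\otimes v+v\otimes u$. The constant matrix $J$ is defined by $Jx=x^\perp$, so that $\dv(qJ)=\nabla^\perp q$.
\item $Y_T$ is the space of measurable matrix fields with $\|F\|_{Y_T}:=\operatorname{ess\,sup}_{0<t<T}t^{1/2}\|F(t)\|_2<\infty$. Note that $\|u\otimes v\|_{Y_T}\le\|u\|_{X_T}\|v\|_{X_T}$.
\item $X_T^0$ and $Y_T^0$ consist of the elements of $X_T$ and $Y_T$ whose norm on $(0,t]$ tends to zero with $t$.
\item We put $\Theta_y(t,x)=\Theta(t,x-y)$. When $y_j$ denotes an atom of $\mu$, with mass $\alpha_j$, we write $\Theta_j=\Theta_{y_j}$ and $\overline U=\sum_j\alpha_j\Theta_j$. The series converges in $X_T$, since $\sum_j|\alpha_j|\le\|\mu\|$.
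\end{enumerate}

\section{Integral formulation and key propositions}

In this section $\Omega$ is an arbitrary open set.

\subsection{The Duhamel operator}

Let $A$ be the nonnegative self-adjoint operator in $H$ with $D(A^{1/2})=V$ and $\|A^{1/2}v\|_2=\|\nabla v\|_2$, and let $S(t)=e^{-tA}$. Sobolev's inequality and the Heinz interpolation inequality, applied to the extension by zero, give
\begin{align}\label{lady}
\|v\|_4\le C\|v\|_{\dot H^{1/2}(\R^2)}\le C\|A^{1/4}v\|_2\le C\|v\|_2^{1/2}\|\nabla v\|_2^{1/2}.
\end{align}
For $F\in L^2$, define $S(t)\PP\dv F\in H$ by $\langle S(t)\PP\dv F,\phi\rangle=-\langle F,\nabla S(t)\phi\rangle$ for $\phi\in H$. By the spectral theorem,
\begin{align}\label{smooth}
\|A^\sigma S(t)\PP\dv F\|_2\le Ct^{-1/2-\sigma}\|F\|_2,\qquad0\le\sigma\le1/2.
\end{align}
We set
\[
\cB[F](t)=\int_0^tS(t-s)\PP\dv F(s)\,ds,
\]
and write $\cB_{\R^2}$ for this operator when the domain is $\R^2$.

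\begin{lemma}\label{lem:B}
Let $F\in Y_T$ and $z=\cB[F]$. The following hold for $0<t\le T$, with constants independent of $\Omega$ and $T$.
\begin{enumerate}[label=(\arabic*)]
\item For $0\le\sigma<1/2$, we have $z\in C((0,T];D(A^\sigma))$ and $t^\sigma\|A^\sigma z(t)\|_2\le C_\sigma\|F\|_{Y_t}$. Moreover,
\begin{align}\label{BL4}
\|z(t)\|_4\le C\int_0^t(t-s)^{-3/4}\|F(s)\|_2\,ds,\qquad\|z\|_{X_T}\le C_0\|F\|_{Y_T}.
\end{align}
\item For $\phi\in V$, we have $|\langle z(t),\phi\rangle|\le2t^{1/2}\|F\|_{Y_t}\|\nabla\phi\|_2$.
\item We have $z\in L^2_{loc}((0,T];V)$, the function $\|z\|_2^2$ is locally absolutely continuous, and
\[
\frac12\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2=-\langle F,\nabla z\rangle,\qquad\int_{t/2}^t\|\nabla z\|_2^2\,ds\le C\|F\|_{Y_t}^2.
\]
\item The field $z$ is the only element of $L^1(0,T;V)$ such that, for almost every $t$,
\begin{align}\label{weaklin}
\langle z(t),\phi\rangle+\int_0^t\langle\nabla z+F,\nabla\phi\rangle\,ds=0,\qquad\phi\in\cD.
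\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{lady}, \eqref{smooth} and $\int_0^t(t-s)^{-1/2-\sigma}s^{-1/2}ds=C_\sigma t^{-\sigma}$. Part (2) follows from $\|\nabla S(t-s)\phi\|_2\le\|\nabla\phi\|_2$.

For $t_0>0$ we have $F\in L^2(t_0,T;L^2)$. On $[t_0,T]$ the field $z$ is therefore the usual variational solution of the Stokes system with data $z(t_0)\in H$. This gives the energy identity. Integrating it over $[t/2,t]$ and using (1) with $\sigma=0$, we obtain (3).

Summation over dyadic intervals now gives $z\in L^1(0,T;V)$. Letting $t_0\to0$ in the variational formulation and using (2), we get \eqref{weaklin} for every $t$. Finally, let $z\in L^1(0,T;V)$ solve \eqref{weaklin} with $F=0$, and put $Z(t)=\int_0^tz$. By density we may take $\phi=Z(t)$. This gives $\frac d{dt}\|Z\|_2^2\le0$, so that $z=0$.
\end{proof}

\subsection{The Stokes flow}

The field $\Theta$ solves the heat equation and satisfies
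\begin{align}\label{Theta}
|\Theta(t,x)|\le\frac{C|x|}{|x|^2+t},\qquad|\nabla\Theta(t,x)|\le\frac C{|x|^2+t}.
\end{align}
By scaling, $t^{1/4}\|\Theta(t)\|_4$ is constant, while $t^{1/4}\|\Theta(t)\|_{L^4(|x|>r)}\to0$ as $t\to0$ for each $r>0$. Hence
\begin{align}\label{separate}
t^{1/2}\big\||\Theta_y||\Theta_{y'}|\big\|_2\le C,\qquad\lim_{t\to0}t^{1/2}\big\||\Theta_y||\Theta_{y'}|\big\|_2=0\quad\text{if }y\ne y'.
\end{align}
Moreover, $\Theta\cdot\nabla\Theta$ is the gradient of a smooth radial function. Thus $\langle\Theta_y\otimes\Theta_y,\nabla\phi\rangle=0$ for $\phi\in\cD$, and by density for $\phi\in V$. In every open set we therefore have
\begin{align}\label{cancel}
\cB[\Theta_y\otimes\Theta_y]=0.
\end{align}

\begin{lemma}\label{lem:stokes}
There is a bounded linear map $(\mu,h,b)\mapsto U^S$ from $\cM(\Omega)\times H\times\widehat V$ to $X_T$ such that $U^S-b\in L^1(0,T;V)$ and $U^S$ satisfies \eqref{weak} without the quadratic term. Furthermore,
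\begin{align}\label{rR}
r:=U^S-\overline U\in X_T^0,\qquad R_0:=U^S\otimes U^S-\sum_j\alpha_j^2\,\Theta_j\otimes\Theta_j\in Y_T^0.
\end{align}
\end{lemma}

\begin{proof}
\underline{Construction.} Since $\chi$ is radial, $\chi_y\Theta_y(t)$ belongs to $\cD$ for $t>0$. By \eqref{Theta}, its $H^1$ norm is at most $Ct^{-1/2}$, uniformly in $y$. Thus
\[
a(t):=\int_\Omega\chi_y\Theta_y(t)\,d\mu(y)
\]
belongs to $X_T\cap L^1(0,T;V)$. As $\|\Theta(t)-K\|_{4/3}=Ct^{1/4}$, the field $a(t)$ converges in $L^{4/3}$ to the first term of \eqref{data} when $t\to0$.

Write $\rho=\rho(y)$. The field
\[
(\pa_t-\Delta)(\chi_y\Theta_y)=-2\nabla\chi_y\cdot\nabla\Theta_y-(\Delta\chi_y)\Theta_y
\]
is the product of $(x-y)^\perp$ and a function of $(t,|x-y|)$. It is supported in $\rho/4\le|x-y|\le\rho/2$ and bounded by $C\rho^{-1}(\rho^2+t)^{-1}$. It thus equals $\nabla^\perp q_y$, where $q_y$ is radial about $y$, supported in $B(y,\rho/2)$ and bounded by $C(\rho^2+t)^{-1}$. In particular,
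\[
t^{1/2}\|q_y(t)\|_2\le\frac{C\rho\,t^{1/2}}{\rho^2+t}.
\]
The right-hand side is uniformly bounded, and tends to zero with $t$ for each $y\in\Omega$. By dominated convergence,
\[
F_0:=J\int_\Omega q_y\,d\mu(y)-\nabla b\in Y_T^0.
\]
Since $(\pa_t-\Delta)(a+b)=\dv F_0$, Lemma \ref{lem:B} shows that
\begin{align}\label{US}
U^S:=a+b+S(t)h-\cB[F_0]
\end{align}
has the properties claimed in the first sentence.

\underline{Proof of \eqref{rR}.} The fields $b$ and $\cB[F_0]$ are in $X_T^0$. So is $S(t)h$, by \eqref{lady} and the density of $V$ in $H$. Let $\mu_c$ be the nonatomic part of $\mu$. Then
\[
a-\overline U=\sum_j\alpha_j(\chi_{y_j}-1)\Theta_j+a_c,\qquad a_c=\int_\Omega\chi_y\Theta_y\,d\mu_c(y).
\]
Each term of the series is in $X_T^0$, hence so is its sum. For $a_c$ we use an observation that goes back to \cite{GMO}. By Minkowski's inequality,
\[
t^{1/2}\|a_c(t)\|_4^2\le\iint t^{1/2}\big\||\Theta_y||\Theta_{y'}|\big\|_2\,d|\mu_c|(y)\,d|\mu_c|(y').
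\]
This tends to zero by \eqref{separate}, because $|\mu_c|\otimes|\mu_c|$ does not charge the diagonal. Thus $r\in X_T^0$. Finally,
\[
R_0=\overline U\odot r+r\otimes r+\sum_{i\ne j}\alpha_i\alpha_j\Theta_i\otimes\Theta_j
\]
belongs to $Y_T^0$, again by \eqref{separate}.
\end{proof}

\subsection{The equation for the remainder}

Write $U=U^S+w$. By Lemma \ref{lem:B}(4), $U$ is a Kato solution if and only if $w\in X_T$ and
\begin{align}\label{eqw}
w=-\cB\big[(U^S+w)\otimes(U^S+w)\big].
\end{align}
In view of \eqref{cancel}, this is the same as
\begin{align}\label{eqw2}
(I+L)w=-\cB[R_0+r\odot w+w\otimes w],\qquad Lw:=\cB[\overline U\odot w].
\end{align}
Our theorems rest on the next three propositions.

\begin{proposition}\label{prop:linear}
There exist $T_0,C_*>0$, depending on $\Omega$ and $\mu$, such that for $0<T\le T_0$ the operator $I+L$ is invertible on $X_T$ and $\|(I+L)^{-1}\|\le C_*$.
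\end{proposition}

\begin{proposition}\label{prop:small}
If $w\in X_T$ solves \eqref{eqw}, then $\|w(t)\|_2\to0$ as $t\to0$, and $w\in X_T^0$.
\end{proposition}

\begin{proposition}\label{prop:apriori}
Let $0<\delta<t_1-t_0<\infty$. Suppose that $v\in C([t_0,t_1);L^4)$ and $w\in C([t_0,t_1);H\cap L^4)$ satisfy $\sup_t\|v(t)\|_4+\|w(t_0)\|_2\le N$ and
\begin{align}\label{restart}
w(t)=S(t-t_0)w(t_0)-\int_{t_0}^tS(t-s)\PP\dv\big((v+w)\otimes(v+w)\big)(s)\,ds.
\end{align}
Then $\|A^{1/4}w(t)\|_2\le C(N,\delta,t_1-t_0)$ for $t_0+\delta\le t<t_1$.
\end{proposition}

The first is proved in Section \ref{sec:vortex} and the other two in Section \ref{sec:energy}. These proofs do not use Sections \ref{sec:BS} and \ref{sec:exist}.

\section{Velocity estimates from the Biot-Savart law}\label{sec:BS}

\subsection{The initial velocity}

Let $g>0$ be the Dirichlet Green function of $-\Delta$ in $\Omega$, and put $BS_\Omega[\mu]=-\int\nabla_x^\perp g(\cdot,y)\,d\mu(y)$. In the half-plane this is \eqref{BS}.

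\begin{lemma}\label{lem:BS}
Let $\Omega\ne\R^2$ be a simply connected domain or a bounded $C^2$ domain. For every $\mu\in\cM(\Omega)$, the field $BS_\Omega[\mu]$ has the form \eqref{data} with the same $\mu$.
\end{lemma}

\begin{proof}
Fix $y\in\Omega$ and write $d=\dist(y,\pa\Omega)$ and $g=g(\cdot,y)$. We claim that $g\le\lambda$ outside $B(y,d/4)$, with $\lambda$ independent of $y$. If $\Omega$ is simply connected, then $g=-\frac1{2\pi}\log|\Phi|$, where $\Phi$ maps $\Omega$ conformally onto the unit disc and $\Phi(y)=0$. Koebe's one-quarter theorem gives first $|\Phi'(y)|\ge1/(4d)$, and then $\Phi(B(y,d/4))\supset B_{1/64}$. This proves the claim in that case. If $\Omega$ is bounded and $C^2$, take an exterior disc of fixed radius touching $\pa\Omega$ at a point nearest to $y$. The claim follows by comparing $g$ with the explicit Green function of the complement of this disc.

The function $m=g+\frac1{2\pi}\log(|\cdot-y|/d)$ is harmonic in $B(y,d)$. It is bounded by $\lambda+1$ by the claim and the maximum principle, so that $|\nabla m|\le C/d$ on $B(y,d/2)$. Also, $\nabla g$ has flux one through the level lines of $g$. The coarea formula thus gives $\int_{\{g\le\eps\}}|\nabla g|^2=\eps$ for all $\eps>0$. Therefore
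\[
h_y:=-\nabla^\perp g-\chi\Big(\frac{\cdot-y}d\Big)K(\cdot-y),
\]
which equals $-\nabla^\perp m$ in $B(y,d/4)$, is bounded in $L^2$ uniformly in $y$. If we replace $g$ by $(g-\eps)_+$ in this formula, we obtain the skew gradient of an $H^1$ function with compact support in $\Omega$. Letting $\eps\to0$, we see that $h_y\in H$.

Next, $b_y:=\big(\chi(\frac{\cdot-y}d)-\chi_y\big)K(\cdot-y)$ belongs to $\cD$. It is zero if $d\le1$. Otherwise it is supported in $|x-y|\ge1/4$, with $|\nabla^kb_y|\le C|x-y|^{-1-k}$ for $k=0,1$. Hence $b_y$ is bounded in $\widehat V$. We conclude by taking $h=\int h_y\,d\mu(y)$ and $b=\int b_y\,d\mu(y)$.
\end{proof}

\subsection{Solutions with integrable vorticity in the half-plane}

We recall the following facts for $\Omega=\R^2_+$.

\begin{enumerate}[label=(S\arabic*)]
\item (\cite{Ukai,BM}; see also \cite[Section 2]{Abe}.) For $1<p<\infty$, the space $L^p_\sigma$ consists of the divergence-free $L^p$ fields with zero normal trace. The operators $S(t)$ form bounded analytic $C_0$-semigroups on these spaces, consistent with and dual to one another. For $1<p\le q<\infty$ and $k=0,1$,
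\[
\|\nabla^kS(t)\PP f\|_q\le Ct^{-k/2-1/p+1/q}\|f\|_p.
\]
\item (\cite[Lemma 2.4]{Abe}.) For $f\in L^1\cap L^{4/3}$, we have $\|\curl S(t)\PP f\|_1\le Ct^{-1/2}\|f\|_1$.
\item (\cite[(1.13), (1.15), (2.13)]{Abe}; see also \cite[Section 1.2]{DG}.) The Stokes vorticity $\omega^S(t)=\curl S(t)\BS[\mu]$ satisfies \eqref{limit}, and $\|\omega^S(t)\|_p\le Ct^{1/p-1}\|\mu\|$ for $1\le p\le2$.
\end{enumerate}

If $U\in L^4_\sigma$ and $\omega=\curl U\in L^1$, then
\begin{align}\label{UBS}
U=\BS[\omega],\qquad\|U\|_{L^{2,\infty}}\le C\|\omega\|_1.
\end{align}
Indeed, $U-\BS[\omega]$ extends by reflection to a harmonic field in $L^{4/3}(\R^2)+L^4(\R^2)$, and hence vanishes. The inequality follows from $K\in L^{2,\infty}$.

In the next two lemmas, $U$ is a mild solution on $(0,T)$ with $\sup_t\|\omega(t)\|_1\le M$, and $C_M$ denotes a constant depending only on $M$. These hypotheses are invariant under the scaling $U\mapsto\lambda U(\lambda^2t,\lambda x)$. By \eqref{mild}, (S1) and the energy estimate for the Stokes system, $\nabla U$ is locally square integrable in space and time. Serrin's interior regularity theorem \cite{Serrin} then shows that all spatial derivatives of $U$ are locally bounded in $(0,T)\times\R^2_+$, and \eqref{vort} holds there.

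\begin{lemma}\label{lem:interior}
Let $x\in\R^2_+$, $0<t<T$ and $\ell=\min\{x_2,\sqrt t\}$. Then $\|\omega(t)\|_{L^2(B(x,\ell/2))}\le C_M/\ell$.
\end{lemma}

\begin{proof}
After a translation and a scaling, \eqref{vort} holds in $(0,1]\times B_1$, and we must bound $\|\omega(1)\|_{L^2(B_{1/2})}$. At all times $\|\omega\|_{L^1(B_1)}\le M$, and $\|U\|_{L^{3/2}(B_1)}\le CM$ by \eqref{UBS}.

Take a smooth $\psi$ with $0\le\psi\le1$, supported in $[1/2,1]\times B_{3/4}$ and equal to $1$ on $\{1\}\times B_{1/2}$. Put $f=\psi^{12}\omega$. Multiplying \eqref{vort} by $\psi^{24}\omega$, we find
\begin{align*}
\frac12\frac d{dt}\|f\|_2^2+\|\nabla f\|_2^2
=\int\omega^2\Big(|\nabla\psi^{12}|^2+\frac12(\pa_t+U\cdot\nabla)\psi^{24}\Big)dx\le C(1+M)\|\psi^{11}\omega\|_6^2.
\end{align*}
We have $\psi^{11}|\omega|=|\omega|^{1/12}|f|^{11/12}$. H\"older's inequality and the Gagliardo-Nirenberg inequality $\|f\|_{11}\le C\|f\|_1^{1/11}\|\nabla f\|_2^{10/11}$ give
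\[
\|\psi^{11}\omega\|_6\le M^{1/12}\|f\|_{11}^{11/12}\le CM^{1/6}\|\nabla f\|_2^{5/6}.
\]
By Young's inequality, $\frac d{dt}\|f\|_2^2\le C_M$. Since $f$ vanishes at time $1/2$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:split}
For each $t\in(0,T)$ we can write $U(t)=v_0+w_0$, where $v_0\in L^4_\sigma$, $w_0\in H\cap L^4_\sigma$ and
\[
t^{1/4}\|v_0\|_4+\|w_0\|_2\le C_M.
\]
\end{lemma}

\begin{proof}
By scaling we may take $t=1$. Let $\omega^i$ and $\omega^b$ be the restrictions of $\omega=\omega(1)$ to $\{x_2>1\}$ and $\{x_2\le1\}$. Set $v_0=\BS[\omega^i]$ and $w_0=\BS[\omega^b]$.

\underline{Away from the boundary.} We have $|v_0|\le2|K|*|\omega^i|$. The part of $K$ outside $B_1$ is in $L^4$, and contributes at most $CM$ to $\|v_0\|_4$. For the other part, tile $\{x_2>1\}$ by squares $Q$ of side $1/2$. Lemma \ref{lem:interior} gives $\|\omega\|_{L^2(Q)}\le C_M$. The sets $Q+B_1$ have bounded overlap, so the Hardy-Littlewood-Sobolev inequality yields
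\[
\big\|(|K|\mathbf 1_{B_1})*|\omega^i|\big\|_4^4\le C\sum_Q\|\omega\|_{L^{4/3}(Q)}^4\le C\sum_Q\|\omega\|_{L^1(Q)}^2\|\omega\|_{L^2(Q)}^2\le C_M.
\]
Thus $v_0\in L^4_\sigma$ with the required bound, and $w_0=U(1)-v_0\in L^4_\sigma$.

\underline{Near the boundary.} The Green function of the half-plane satisfies
\[
0<g(x,y)=\frac1{2\pi}\log\frac{|x-y^*|}{|x-y|}\le\frac1{2\pi}\log\Big(1+\frac{2x_2}{|x-y|}\Big).
\]
Hence $g(x,\cdot)\le1$ outside $B(x,x_2/2)$, and its $L^2$ norm on this ball is at most $Cx_2$. For $x_2\le1$, Lemma \ref{lem:interior} gives
\[
\int g(x,y)|\omega(y)|\,dy\le M+Cx_2\|\omega\|_{L^2(B(x,x_2/2))}\le C_M.
\]
Let $\omega_n$ be the restriction of $\omega$ to $[-n,n]\times[1/n,1]$. It is bounded and compactly supported, so $\BS[\omega_n]\in H$ and
\[
\|\BS[\omega_n]\|_2^2=\iint g(x,y)\omega_n(x)\omega_n(y)\,dx\,dy\le MC_M.
\]
Since $\omega_n\to\omega^b$ in $L^1$, these fields converge to $w_0$ in $L^{2,\infty}$. Therefore $w_0\in H$ and $\|w_0\|_2^2\le MC_M$.
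\end{proof}

\section{Proof of the main theorems: existence part}\label{sec:exist}

\subsection{Arbitrary open sets}\label{sec:existgen}

Let $\eps=(8C_0C_*)^{-1}$, with $C_0$ from \eqref{BL4} and $C_*$ from Proposition \ref{prop:linear}. By \eqref{rR}, there is $T_1\le T_0$ such that
\begin{align}\label{smallness}
\|r\|_{X_{T_1}}<\eps,\qquad\|R_0\|_{Y_{T_1}}<\eps^2.
\end{align}
For $T'\le T_1$, consider the map
\begin{align}\label{map}
w\mapsto-(I+L)^{-1}\cB[R_0+r\odot w+w\otimes w]
\end{align}
on the closed ball of radius $\eps$ in $X_{T'}$. Its values have norm at most $4C_0C_*\eps^2=\eps/2$, and its Lipschitz constant is at most $4C_0C_*\eps=1/2$. Hence \eqref{eqw2} has exactly one solution in this ball. This gives a Kato solution on $(0,T_1]$.

A solution of \eqref{eqw} on $(0,t_0]$ can be continued by solving \eqref{restart} with $v=U^S$. By \eqref{lady} and \eqref{smooth}, Picard iteration converges in $C([t_0,t_0+\delta];L^4)$. Here $\delta\in(0,1]$ depends only on upper bounds for $\|A^{1/4}w(t_0)\|_2$ and $\sup_{[t_0,t_0+1]}\|U^S\|_4$. If the maximal existence time were finite, both quantities would stay bounded as $t_0$ approaches it, by Proposition \ref{prop:apriori} and Lemma \ref{lem:stokes}. The solution is therefore global.

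Since $U-\overline U=r+w$, the limit \eqref{oseen} follows from \eqref{rR} and Proposition \ref{prop:small}. \qed

\subsection{The half-plane}\label{sec:existhalf}

By Lemma \ref{lem:BS}, $U_0=\BS[\mu]$ has the form \eqref{data}. Let $U=U^S+w$ be the solution just constructed.

\underline{The integral equation.} We first check that $U^S(t)=S(t)U_0$, where $S(t)$ acts on $L^{4/3}_\sigma+L^2_\sigma+L^4_\sigma$ as in (S1). The field $\chi_y\Theta_y$ is continuous on $[0,\infty)$ with values in $L^{4/3}_\sigma$, and it is smooth and compactly supported for $t>0$. Duhamel's formula gives
\[
S(t)\big(\chi_yK(\cdot-y)\big)=\chi_y\Theta_y(t)-\cB[q_yJ](t).
\]
Likewise $S(t)b=b+\cB[\nabla b](t)$ for $b\in\cD$, and by density for $b\in\widehat V$. Integrating in $y$ and comparing with \eqref{US}, we get $U^S(t)=S(t)U_0$. Thus the Kato solutions are exactly the fields $U\in X_T$ such that
\begin{align}\label{mild0}
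U(t)=S(t)U_0-\cB[U\otimes U](t).
\end{align}
In particular, $U$ is a mild solution on $(0,\infty)$.

\underline{Estimates of the vorticity.} Fix $T<\infty$ and let $t\le T$. By (S3) and Lemma \ref{lem:B}(3), $\int_{t/2}^t\|\omega\|_2^2\,ds\le C$. For almost every $s$ we have $U(s)\in\widehat V$. Then $\dv(U\otimes U)=\omega U^\perp+\frac12\nabla|U|^2$, with all terms in $L^{4/3}$. Hence
\begin{align}\label{duhvort}
w(t)=-\int_0^tS(t-s)\PP(\omega U^\perp)(s)\,ds,\qquad\omega=\omega^S+\curl w.
\end{align}
Since $\|\omega U^\perp\|_{4/3}\le Cs^{-1/4}\|\omega\|_2$, we deduce from (S1) and (S3) that
\[
\|\omega(t)\|_2\le Ct^{-1/2}+C\int_0^t(t-s)^{-3/4}s^{-1/4}\|\omega(s)\|_2\,ds.
\]
Lemma \ref{lem:boot} gives $\|\omega(t)\|_2\le Ct^{-1/2}$. So $\|\omega U^\perp\|_{4/3}\le Cs^{-3/4}$, and (S1) with $p=q=4/3$ gives $\|\omega(t)\|_{4/3}\le Ct^{-1/4}$. In turn $\|\omega U^\perp\|_1\le Cs^{-1/2}$, and (S2) gives $\|\omega(t)\|_1\le C$. Together with \eqref{UBS}, this proves \eqref{bounds}.

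\underline{Initial condition.} By these bounds, the integral in \eqref{duhvort} converges in $V$ for every $t$. For $\varphi\in C_c^\infty(\R^2)$, Proposition \ref{prop:small} then gives
\[
\int_{\R^2_+}\varphi\,\curl w(t)\,dx=-\langle w(t),\nabla^\perp\varphi\rangle\longrightarrow0\qquad\text{as }t\to0.
\]
As $\curl w$ is bounded in $L^1$, it tends to zero vaguely on $\overline{\R^2_+}$. Now \eqref{limit} follows from (S3). This proves Theorem \ref{thm:half}(1). \qed

\section{Estimates near the point vortices}\label{sec:vortex}

\subsection{A Liouville theorem in the plane}

We use two published results on the Oseen vortex.

\begin{enumerate}[label=(O\arabic*)]
\item (\cite[Proposition 1.3]{GW}.) Let $\omega\in C((0,T);L^1(\R^2)\cap L^\infty(\R^2))$ solve the integral form of \eqref{vort} between positive times, with $U=K*\omega$. If $\omega$ is bounded in $L^1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\omega(t)=\alpha G_t$.
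\item (\cite[Section 4]{GW}, \cite[Proposition 4.6]{GG}.) Let $\alpha\in\R$, $m>2$ and $L^2(m)=L^2(\R^2,(1+|\eta|^2)^md\eta)$. Let $T_\alpha(\tau)$ be the semigroup on $L^2(m)$ defined by
\begin{align}\label{linoseen}
\pa_\tau\mathcal W+\alpha\Theta(1,\cdot)\cdot\nabla\mathcal W+\alpha(K*\mathcal W)\cdot\nabla G_1=\Delta\mathcal W+\tfrac12\eta\cdot\nabla\mathcal W+\mathcal W.
\end{align}
There are $C,\nu>0$ such that $\|T_\alpha(\tau)\mathcal W\|_{L^2(m)}\le Ce^{-\nu\tau}\|\mathcal W\|_{L^2(m)}$ for all $\tau\ge0$, whenever $\int\mathcal W\,d\eta=0$.
\end{enumerate}

Our rescaled limits satisfy only a bound on the velocity. The next lemma shows that this is enough to apply (O1) and (O2).

\begin{lemma}\label{lem:liouville}
Let $\alpha\in\R$ and $\kappa\in\{0,1\}$. If $z\in X_1$ and $z=-\cB_{\R^2}[\alpha\Theta\odot z+\kappa z\otimes z]$, then $z=0$.
\end{lemma}

\begin{proof}
Let $\zeta=\curl z$. By Lemma \ref{lem:B}(3), $z(s)\in H^1$ for almost every $s$, and $\int_{t/2}^t\|\zeta\|_2^2\,ds\le C$. Taking the curl of the equation, we obtain
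\begin{align}\label{zeta}
\zeta(t)=-\int_0^t\dv e^{(t-s)\Delta}Q(s)\,ds,\qquad Q=(\alpha\Theta+\kappa z)\zeta+\alpha zG_s.
\end{align}
We have $\|Q(s)\|_{4/3}\le Cs^{-1/4}\|\zeta(s)\|_2+Cs^{-3/4}$. The heat kernel estimates and Lemma \ref{lem:boot} give $\|\zeta(t)\|_2\le Ct^{-1/2}$. Returning to \eqref{zeta}, we find successively
\[
\|Q(s)\|_{4/3}\le Cs^{-3/4},\quad\|\zeta(t)\|_{4/3}\le Ct^{-1/4},\quad\|Q(s)\|_1\le Cs^{-1/2},\quad\|\zeta(t)\|_1\le C.
\]
It also follows from \eqref{zeta} that $\int\zeta(t)\,dx=0$, and that $|\langle\zeta(t),\varphi\rangle|\le Ct^{1/2}\|\nabla\varphi\|_\infty$ for $\varphi\in C_c^\infty(\R^2)$. Moreover $z=K*\zeta$, since the difference is harmonic and belongs to $L^4$.

\underline{The case $\kappa=1$.} Put $\omega=\alpha G_t+\zeta$ and $u=K*\omega=\alpha\Theta+z$. Since $\dv(\Theta G_t)=0$, we have
\[
\omega(t)=\alpha G_t-\int_0^t\dv e^{(t-s)\Delta}(u\omega)(s)\,ds.
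\]
We restart this equation at positive times. Locally uniformly in $t>0$, the bound on $u\omega$ in $L^{4/3}$ gives a bound on $\omega$ in $L^3$. This bounds $u$ in $L^\infty$, and thus $u\omega$ in $L^1\cap L^3$. Hence $\omega\in C((0,1];L^1\cap L^\infty)$. Also, $\omega$ is bounded in $L^1$ and tends weakly to $\alpha\delta_0$. By (O1), $\zeta=0$.

\underline{The case $\kappa=0$.} We gain spatial decay one power at a time, as in \cite[Section 2.1]{GW}. Let $\varrho_t(x)=1+|x|/\sqrt t$ and
\[
N_m=\sup_{0<t\le1}t^{1/4}\|\varrho_t^m\zeta(t)\|_{4/3}.
\]
We know that $N_0<\infty$. Since $\varrho_s|\Theta(s)|\le Cs^{-1/2}$ and $\|\varrho_s^{m+1}G_s\|_2=C_ms^{-1/2}$,
\[
\|\varrho_s^{m+1}Q(s)\|_{4/3}\le C_m(N_m+1)s^{-3/4}.
\]
For $s<t$ we have $\varrho_t(x)\le\varrho_{t-s}(x-y)\varrho_s(y)$. Young's inequality in \eqref{zeta} therefore gives
\[
N_{m+1}+\sup_{0<t\le1}t^{1/2}\|\varrho_t^{m+1}\zeta(t)\|_2\le C_m(N_m+1).
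\]
By induction, $\mathcal W(\tau,\eta):=e^\tau\zeta(e^\tau,e^{\tau/2}\eta)$ is bounded in $L^2(3)$ for $\tau\le0$. It has mean zero and solves the integral form of \eqref{linoseen}. By Gronwall's lemma, solutions of this integral equation that are locally bounded in $L^{4/3}$ are determined by their initial value. Thus $\mathcal W(\tau)=T_\alpha(\tau-\tau')\mathcal W(\tau')$ for $\tau'<\tau\le0$. Letting $\tau'\to-\infty$ and using (O2), we get $\mathcal W=0$.
\end{proof}

\subsection{Rescaling at an atom}

Fix an atom $y_j$ and a sequence $t_n\to0^+$. For vector fields $v_n$ and matrix fields $F_n$, and for $0<s\le1$, set
\[
\widetilde v_n(s,x)=t_n^{1/2}v_n(t_ns,y_j+t_n^{1/2}x),\qquad\widetilde F_n(s,x)=t_nF_n(t_ns,y_j+t_n^{1/2}x).
\]
We use the same notation when the field does not depend on $n$. These maps are isometries from $X_{t_n}$ to $X_1$ and from $Y_{t_n}$ to $Y_1$, and $\|\widetilde v_n(s)\|_2=\|v_n(t_ns)\|_2$. Every other atom is sent to infinity. By \eqref{Theta} and dominated convergence in the series,
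\begin{align}\label{Ubarlimit}
\widetilde{\overline U}_n(s)\longrightarrow\alpha_j\Theta(s)\quad\text{locally uniformly in }\R^2,\text{ for each }s\in(0,1].
\end{align}
Splitting $\R^2$ into a large ball and its complement, we also see that, for fixed $s>0$,
\begin{align}\label{core}
\sup_n\|f_n\|_4<\infty\ \text{ and }\ f_n\to0\text{ in }L^2_{loc}\quad\Longrightarrow\quad\big\||\Theta(s)||f_n|\big\|_2\to0.
\end{align}

\begin{lemma}\label{lem:compact}
Let $\sup_n\|F_n\|_{Y_{t_n}}<\infty$ and $z_n=\cB[F_n]$. There is a subsequence along which $\widetilde z_n(s)$ converges in $L^2_{loc}(\R^2)$, for every $s\in(0,1]$, to a limit $z(s)$. If along this subsequence $\widetilde F_n(s)\to F(s)$ in $L^1_{loc}(\R^2)$ for almost every $s$, then $F\in Y_1$ and $z=\cB_{\R^2}[F]$.
\end{lemma}

\begin{proof}
The fields $\widetilde z_n(s)$ are divergence-free in all of $\R^2$. By Lemma \ref{lem:B}(1) and \eqref{lady},
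\begin{align}\label{H12}
\|\widetilde z_n(s)\|_2+s^{1/4}\|\widetilde z_n(s)\|_{\dot H^{1/2}(\R^2)}\le C.
\end{align}
Let $\phi\in C_c^\infty(\R^2)$ be divergence-free. Since $y_j\in\Omega$, the field $\phi((\cdot-y_j)/t_n^{1/2})$ belongs to $\cD$ for large $n$. Then \eqref{weaklin} gives
\begin{align}\label{rescaledweak}
\langle\widetilde z_n(s),\phi\rangle=\int_0^s\big(\langle\widetilde z_n,\Delta\phi\rangle-\langle\widetilde F_n,\nabla\phi\rangle\big)\,ds'.
\end{align}
The integrand is bounded by $C_\phi(s')^{-1/2}$, so the left-hand side is equicontinuous in $s$. Such fields $\phi$ are dense in $L^2_\sigma(\R^2)$. By the Arzel\`a-Ascoli theorem and a diagonal argument, a subsequence satisfies $\widetilde z_n(s)\rightharpoonup z(s)$ in $L^2(\R^2)$ for every $s$. By \eqref{H12} and Rellich's theorem, the convergence is strong in $L^2_{loc}$.

Under the additional assumption, $F\in Y_1$ by Fatou's lemma, and we can pass to the limit in \eqref{rescaledweak}. Take $\phi=\nabla^\perp\varphi$ with $\varphi\in C_c^\infty(\R^2)$. We find that the curl of $z-\cB_{\R^2}[F]$ solves the heat equation with zero initial data. It is bounded in $H^{-1}$, so it vanishes. A field in $L^2(\R^2)$ with zero divergence and zero curl is zero.
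\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:linear}.}
By the method of continuity, it suffices to find $T_0$ and $C_*$ such that
\[
\|w\|_{X_T}\le C_*\|(I+\theta L)w\|_{X_T}\qquad\text{for all }T\le T_0,\ \theta\in[0,1],\ w\in X_T.
\]
Suppose that there are no such constants. Then there exist $T_n\to0$, $\theta_n\to\theta$ and $w_n$ with $\|w_n\|_{X_{T_n}}=1$, such that
\[
\|w_n-z_n\|_{X_{T_n}}\to0,\qquad\text{where }z_n=\cB[F_n],\quad F_n=-\theta_n\overline U\odot w_n.
\]
For large $n$, choose $t_n\le T_n$ with $t_n^{1/4}\|z_n(t_n)\|_4\ge1/2$. By \eqref{BL4},
\begin{align}\label{contra}
\frac12\le C\sum_j|\alpha_j|\int_0^1(1-s)^{-3/4}m_{n,j}(s)\,ds,
\end{align}
where
\[
m_{n,j}(s):=t_n^{1/2}\big\||\Theta_j(t_ns)||w_n(t_ns)|\big\|_2\le Cs^{-1/2}.
\]

Fix $j$ and rescale at $y_j$. From any subsequence we can extract a further one as in Lemma \ref{lem:compact}, with limit $z$. Since $\widetilde w_n-\widetilde z_n\to0$ in $X_1$, we also have $\widetilde w_n(s)\to z(s)$ in $L^2_{loc}$. By \eqref{Ubarlimit}, $\widetilde F_n(s)\to-\theta\alpha_j(\Theta\odot z)(s)$ in $L^1_{loc}$. Hence $z=-\cB_{\R^2}[\theta\alpha_j\Theta\odot z]\in X_1$, and Lemma \ref{lem:liouville} with $\kappa=0$ gives $z=0$.

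It follows that the whole sequence $\widetilde w_n(s)$ tends to zero in $L^2_{loc}$, for every $s$. By \eqref{core}, $m_{n,j}(s)=\||\Theta(s)||\widetilde w_n(s)|\|_2\to0$. This holds for every $j$ and $s$. Since $\sum_j|\alpha_j|<\infty$, the right-hand side of \eqref{contra} tends to zero by dominated convergence. This is a contradiction. \qed

\medskip

The same argument applies to the nonlinear equation.

\begin{lemma}\label{lem:core}
If $w\in X_T$ solves \eqref{eqw}, then $\overline U\odot w\in Y_T^0$.
\end{lemma}

\begin{proof}
Fix $j$ and any sequence $t_n\to0^+$. Apply Lemma \ref{lem:compact} with $F_n=-U\otimes U$, where $U=\overline U+r+w$. Along a subsequence, $\widetilde w_n(s)\to z(s)$ in $L^2_{loc}$ for every $s$. By \eqref{rR} and \eqref{Ubarlimit}, $\widetilde U_n(s)\to\alpha_j\Theta(s)+z(s)$ in $L^2_{loc}$. The second part of Lemma \ref{lem:compact} and \eqref{cancel} now give
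\[
z=-\cB_{\R^2}[\alpha_j\Theta\odot z+z\otimes z]\in X_1.
\]
By Lemma \ref{lem:liouville} with $\kappa=1$, $z=0$. Taking $s=1$ in \eqref{core}, we obtain $t_n^{1/2}\||\Theta_j(t_n)||w(t_n)|\|_2\to0$ along the subsequence. The sequence $t_n$ was arbitrary, so $\Theta_j\odot w\in Y_T^0$. The series $\sum_j\alpha_j\Theta_j\odot w$ converges in $Y_T$, and $Y_T^0$ is closed.
\end{proof}

\section{Energy estimates up to the boundary}\label{sec:energy}

\noindent\textbf{Proof of Proposition \ref{prop:small}.}
By \eqref{eqw2},
\[
w=-\cB[R+w\otimes w],\qquad R:=R_0+r\odot w+\overline U\odot w.
\]
Lemmas \ref{lem:stokes} and \ref{lem:core} show that $R\in Y_T^0$. The energy $E(t)=\|w(t)\|_2^2$ is bounded on $(0,T]$ by Lemma \ref{lem:B}(1). Since $\langle w\otimes w,\nabla w\rangle=0$ when $w\in V$, Lemma \ref{lem:B}(3) gives, for almost every $t$,
\[
E'+\|\nabla w\|_2^2\le\|R\|_2^2.
\]
Put $N=1+\|U^S+w\|_{X_T}^2$. We apply Lemma \ref{lem:B}(2) to \eqref{eqw} with $\phi=w(t)$, and obtain
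\[
E(t)\le2Nt^{1/2}\|\nabla w(t)\|_2.
\]

Given $\eps>0$, choose $t_\eps$ with $\|R\|_{Y_{t_\eps}}\le\eps$. The last two inequalities yield
\[
tE'(t)\le\eps^2-\frac{E(t)^2}{4N^2}\qquad\text{for almost every }t\in(0,t_\eps).
\]
Suppose that $E(t_*)>2N\eps$ for some $t_*<t_\eps$. The function $E$ is decreasing wherever it exceeds $2N\eps$, so $E\ge E(t_*)$ on $(0,t_*)$. Hence $tE'\le-c<0$ on that interval, and $E(t)\ge c\log(t_*/t)$. This contradicts the boundedness of $E$. Therefore $E\le2N\eps$ on $(0,t_\eps)$, which proves that $E(t)\to0$.

Finally, by \eqref{lady}, interpolation and Lemma \ref{lem:B}(1),
\[
t^{1/4}\|w(t)\|_4\le C\|w(t)\|_2^{1/3}\big(t^{3/8}\|A^{3/8}w(t)\|_2\big)^{2/3}\le CN^{2/3}E(t)^{1/6}.
\]
Thus $w\in X_T^0$. \qed

\medskip

\noindent\textbf{Proof of Proposition \ref{prop:apriori}.}
Below, $C_1$ and $C_2$ depend only on $N$ and $t_1-t_0$. The energy identity holds on compact subintervals of $[t_0,t_1)$. With \eqref{lady} it gives
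\[
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2=\langle v\otimes v+v\odot w,\nabla w\rangle\le\frac12\|\nabla w\|_2^2+CN^4\big(1+\|w\|_2^2\big).
\]
Gronwall's lemma bounds $\sup_t\|w\|_2^2+\int_{t_0}^{t_1}\|\nabla w\|_2^2\,dt$. The function $f=1+\|A^{1/4}w\|_2$ is continuous on $(t_0,t_1)$. By \eqref{lady}, \eqref{smooth} and \eqref{restart}, it satisfies
\[
\int_{t_0}^{t_1}f^4\,dt\le C_1,\qquad f(s')\le f(s)+C_2\int_s^{s'}(s'-t)^{-3/4}f(t)^2\,dt\quad\text{for }t_0<s<s'<t_1.
\]

Consider an interval $[s,s']$ on which $f(s)=\lambda\le f\le2\lambda=f(s')$. The second inequality gives $\lambda\le16C_2\lambda^2(s'-s)^{1/4}$. Hence
\[
\int_s^{s'}f^4\,dt\ge\lambda^4(s'-s)\ge(16C_2)^{-4}.
\]
Choose $s_0\in(t_0,t_0+\delta)$ with $f(s_0)^4\le C_1/\delta$. If $f(t)\ge2^kf(s_0)$ for some $t>s_0$, then $[s_0,t]$ contains $k$ intervals of the above type with disjoint interiors. So $k\le C_1(16C_2)^4$, and this bounds $f$ on $[t_0+\delta,t_1)$. \qed

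\section{Proof of the main theorems: uniqueness part}

\subsection{Arbitrary open sets}

Let $U^S+w_1$ and $U^S+w_2$ be two Kato solutions on $(0,T]$. By Proposition \ref{prop:small}, there is $T'\le\min\{T,T_1\}$ such that $w_1$ and $w_2$ both lie in the ball of $X_{T'}$ on which \eqref{map} is a contraction. Hence $w_1=w_2$ on $(0,T']$. For $T'\le t\le T$, \eqref{eqw} and \eqref{BL4} give
\begin{align}\label{gronwall}
\|(w_1-w_2)(t)\|_4\le C\int_{T'}^t(t-s)^{-3/4}\|(w_1-w_2)(s)\|_4\,ds.
\end{align}
By Gronwall's lemma for weakly singular kernels, $w_1=w_2$ on $(0,T]$.

It remains to prove the Lipschitz dependence, for which we may assume $T>T_1$. Fix $(\mu,h,b)$, and with it $\alpha_j$, $\Theta_j$, $\overline U$, $L$, $\eps$ and $T_1$. For nearby data, define $r$ and $R_0$ by the formulas in \eqref{rR}, using the new Stokes flow but the fixed atoms. Then \eqref{eqw} is still equivalent to \eqref{eqw2}. By Lemma \ref{lem:stokes}, $(r,R_0)\in X_{T_1}\times Y_{T_1}$ is a locally Lipschitz function of the data, and \eqref{smallness} persists in a neighborhood of $(\mu,h,b)$. There, the fixed point of \eqref{map} in $X_{T_1}$ is Lipschitz in the data. By uniqueness, it gives the Kato solution.

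Proposition \ref{prop:apriori}, with $t_0=\delta=T_1/2$ and $t_1=T$, bounds these solutions in $C([T_1,T];L^4)$ uniformly in this neighborhood. Two of them therefore satisfy \eqref{gronwall} with $T'=T_1$, up to an additional term bounded by a constant times the distance between their data. Gronwall's lemma completes the proof of Theorem \ref{thm:general}. \qed

\subsection{The half-plane}

Let $U$ be as in Theorem \ref{thm:half}(2), and let $M=\sup_t\|\omega(t)\|_1$.

\underline{The bound in Kato's class.} We claim that
\begin{align}\label{typeI}
\|U(t)\|_4\le C_Mt^{-1/4},\qquad0<t<T.
\end{align}
By scaling it suffices to treat $t=2<T$. Write $U(1)=v_0+w_0$ as in Lemma \ref{lem:split}. On $[1,2]$, put $v(t)=S(t-1)v_0$ and $w=U-v$. By (S1), $\|v(t)\|_4\le C_M$. By \eqref{mild}, $w$ belongs to $C([1,2];H\cap L^4)$ and solves \eqref{restart} with $t_0=1$ and $\|w(1)\|_2\le C_M$. Proposition \ref{prop:apriori} and \eqref{lady} give $\|w(t)\|_4\le C_M$ on $[3/2,2)$, and by continuity at $t=2$. This proves \eqref{typeI}.

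\underline{The equation from time zero.} Let $\phi\in\cD$. By \eqref{mild},
\begin{align}\label{dual}
\langle U(t),\phi\rangle=\langle U(s),S(t-s)\phi\rangle+\int_s^t\langle(U\otimes U)(t'),\nabla S(t-t')\phi\rangle\,dt'.
\end{align}
By \eqref{typeI}, the integral tends to $-\langle\cB[U\otimes U](t),\phi\rangle$ as $s\to0$. To handle the first term, note that for $f\in L^{4/3}\cap L^4$ and $\nu\in\cM(\R^2_+)$,
\[
\langle\BS[\nu],f\rangle=\int\Psi_f\,d\nu,\qquad\Psi_f(y)=\int_{\R^2_+}\big(K(x-y)-K(x-y^*)\big)\cdot f(x)\,dx.
\]
Since $K\in L^{4/3}+L^4$, the function $\Psi_f$ is continuous, tends to zero at infinity, and satisfies $\|\Psi_f\|_\infty\le C(\|f\|_{4/3}+\|f\|_4)$. It also vanishes on $\{y_2=0\}$. It is thus a uniform limit of functions in $C_c^\infty(\R^2_+)$. The hypotheses on $\omega$ and \eqref{UBS} then give $\langle U(s),f\rangle\to\langle U_0,f\rangle$ as $s\to0$, where $U_0=\BS[\mu]$.

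By (S1), $S(t-s)\phi\to S(t)\phi$ in $L^{4/3}\cap L^4$. So the first term on the right of \eqref{dual} tends to $\langle U_0,S(t)\phi\rangle=\langle S(t)U_0,\phi\rangle$. As $\cD$ is dense in $L^{4/3}_\sigma$, we conclude that $U$ satisfies \eqref{mild0}.

By Section \ref{sec:existhalf}, $U$ is a Kato solution on $(0,T']$ for every $T'<T$. Theorem \ref{thm:general} shows that it is the solution constructed there. This completes the proof of Theorem \ref{thm:half}. \qed

\appendix

\section{A technical lemma}

The following lemma turns a bound on time averages into a pointwise bound. It requires no smallness of the constant.

\begin{lemma}\label{lem:boot}
Let $f:(0,T]\to[0,\infty]$ be measurable, with $\sup_{0<t\le T}\int_{t/2}^tf^2\,ds<\infty$ and
\[
f(t)\le Ct^{-1/2}+C\int_0^t(t-s)^{-3/4}s^{-1/4}f(s)\,ds,\qquad0<t\le T.
\]
Then $\sup_{0<t\le T}t^{1/2}f(t)<\infty$.
\end{lemma}

\begin{proof}
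Put $\varphi(\tau)=e^{\tau/2}f(e^\tau)$ for $\tau\le\log T$, and $\varphi(\tau)=0$ otherwise. Let $L^p_{ul}$ be the space of functions on $\R$ whose $L^p$ norms on unit intervals are uniformly bounded. The hypotheses say that $\varphi\in L^2_{ul}$ and
\[
\varphi\le C+Ck*\varphi,\qquad k(\sigma)=(1-e^{-\sigma})^{-3/4}e^{-\sigma/4}\mathbf 1_{\{\sigma>0\}}.
\]
We have $\sum_{n\ge0}\|k\|_{L^{6/5}(n,n+1)}<\infty$. By Young's inequality, convolution with $k$ maps $L^p_{ul}$ to $L^q_{ul}$ when $1/q=1/p-1/6$. Hence $\varphi$ belongs to $L^3_{ul}$, then to $L^6_{ul}$, and is finally bounded.
\end{proof}

\end{document}
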